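\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{{\rm id}}

\begin{document}
\title{Berger's conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\parindent=0pt
\parskip=4pt

\begin{abstract}
We prove that if all geodesics of a Riemannian metric on the
three-sphere are closed, then all its prime geodesics have the same
length. This completes the proof of Berger's conjecture for spheres,
and for all manifolds of odd dimension. The result holds more
generally for reversible Reeb flows on the unit cotangent bundle of
$S^3$. It is obtained by computing positive symplectic homology twice,
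from the given flow and from the round one. As an application, every
metric on $\R P^3$ with all geodesics closed has constant curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

{\bf Besse and Zoll flows. }
A closed connected Riemannian manifold is called {\em Besse} if all
its geodesics are closed, and {\em Zoll} if in addition all prime
geodesics have the same length. Berger conjectured that every simply
connected Besse manifold is Zoll. This was proved for $S^2$ by Gromoll
and Grove~\cite{GG}, and for topological spheres of dimension at least
four by Radeschi and Wilking~\cite{RW}. Neither proof applies to
$S^3$, and to our knowledge this case has remained open. We settle it
here, in the wider setting of Reeb flows.

Let $\Sigma=S^*S^3\cong S^3\times S^2$ be the unit cotangent bundle,
with its standard cooriented contact structure $\xi$. A contact form
$\alpha$ for $\xi$ is called
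\begin{description}
\item[(i)] {\em Besse} if all its Reeb orbits are closed;
\item[(ii)] {\em Zoll} if they are all closed and have the same
minimal period;
\item[(iii)] {\em reversible} if there is a smooth involution $\iota$
of $\Sigma$ without fixed points such that $\iota^*\alpha=-\alpha$.
\end{description}

\begin{thm}\label{main}
Every reversible Besse contact form on $(S^*S^3,\xi)$ is Zoll.
Moreover, it is strictly contactomorphic to the contact form of a
round metric.
\end{thm}

The geodesic flow of a Riemannian or reversible Finsler metric is the
Reeb flow of a reversible contact form, with $\iota(q,p)=(q,-p)$. So
we obtain

\begin{cor}\label{berger}
If all geodesics of a Riemannian or reversible Finsler metric on $S^3$
are closed, then all prime geodesics have the same length.
\end{cor}
\medskip

{\bf Floer homology. }
Contact forms for $\xi$ correspond to fibrewise star-shaped
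hypersurfaces in $T^*S^3$. Cieliebak and Frauenfelder~\cite{CF}
attach to such a hypersurface the Floer homology of Rabinowitz's
action functional and show that it is unchanged by deformations. They
evaluate it for $S^*S^n$, $n\geq 4$, using the round metric. There the
functional is Morse-Bott and the indices leave no room for a
differential. The answer is then used to restrict the embeddings of
$S^*S^n$.

A similar computation restricts the flows on $S^*S^3$. Every
Besse form gives a Morse-Bott functional, and its critical manifolds
have to reproduce the homology found for the round metric. We work
with the part $HF^+_*$ generated by orbits of positive period and with
its $S^1$-equivariant version $HF^{+,S^1}_*$, both over $\Q$. The
class $a\in H^3(T^*S^3;\Q)$ dual to a cotangent fibre acts on $HF_*^+$
by cap product.

\begin{prop}\label{compute}
For every contact form on $(S^*S^3,\xi)$ we have
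$$
  \sum_k\dim HF_k^{+,S^1}\,t^k=\frac{t^2(1+t^2)}{1-t^2},
$$
and the map $a\,\cap:HF_5^+\to HF_2^+$ is nonzero.
\end{prop}

This proposition is not new, since it can also be read off from the
homology of the free loop space of $S^3$. The main work is to show
that its first half leaves only one candidate for a counterexample.

\begin{prop}\label{candidate}
Suppose that a reversible Besse contact form on $(S^*S^3,\xi)$ with
least common period $1$ is not Zoll. Then the orbits of minimal period
less than $1$ form a submanifold $C\cong\R P^3$ which is homologous to
zero in $S^*S^3$.
\end{prop}

The second half of Proposition~\ref{compute} then forces the
projection $C\to S^3$ to have nonzero degree. This contradiction
proves Theorem~\ref{main}.
\medskip

{\bf Applications and discussion. }
Together with~\cite{RW}, our result gives

\begin{cor}\label{odd}
Every simply connected Besse manifold of odd dimension is Zoll.
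\end{cor}

\textbf{Proof: }
By the Bott-Samelson theorem, a simply connected Besse manifold has
the integral cohomology ring of a compact rank one symmetric space;
see~\cite[Chapter 7]{Besse} and~\cite{FLSc}. In odd dimensions it is
therefore a homotopy sphere. By the Poincar\'e conjecture it is
homeomorphic to a sphere, and diffeomorphic to $S^3$ in dimension
three. Now apply~\cite{RW} or Corollary~\ref{berger}.
\hfill$\square$

Lin and Schmidt~\cite{LS} showed that Besse metrics on $\R P^n$ have
constant curvature for $n\neq3$. The exception can now be removed.
The following statement is proved in Appendix~\ref{app}.

\begin{cor}\label{even}
A Besse metric on a closed three-manifold whose fundamental group has
finite even order has constant curvature. This applies in particular
to $\R P^3$ and to the Poincar\'e homology sphere.
\end{cor}

{\em Example. }
Theorem~\ref{main} depends on the contact structure. For $k\geq2$
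consider the Brieskorn manifold
$$
  \{z_0^2+z_1^2+z_2^2+z_3^{2k}=0\}\cap S^7\;\cong\;S^3\times S^2.
$$
The circle action with weights $(k,k,k,1)$ is the Reeb flow of a
contact form. Complex conjugation reverses this form and has no fixed
points. The orbits in $\{z_3=0\}\cong\R P^3$ are $k$ times shorter
than the others. So the configuration of Proposition~\ref{candidate}
does occur, and its indices satisfy the identity~(\ref{count}) below.
This explains why counting equivariant Betti numbers does not suffice
in dimension three. That these contact structures differ from $\xi$
was shown by Uebele~\cite{Uebele}.

{\em Remarks. }
(1) Reversibility cannot be dropped. Katok's Finsler metrics with
rational parameters include Besse metrics on $S^3$ which are not Zoll,
see~\cite{Ziller}.

(2) We take from Radeschi and Wilking~\cite{RW} the idea that, for a
Besse metric, parity makes the equivariant Morse theory perfect, and
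that this should be combined with the reversal of geodesics. The
additional steps here are the determination of the space of orbits and
the use of the cap product. The version of the Gromoll-Grove theorem
for Reeb flows is due to Frauenfelder, Lange and Suhr~\cite{FLSu}.

(3) We do not prove Berger's conjecture in general. The cases not
covered by~\cite{GG}, \cite{RW} and this paper are the manifolds with
the cohomology of $\C P^m$ or $\mathbb{H}P^m$, $m\geq2$, or of the
Cayley plane.

\section{Periodic Reeb flows}\label{sec:besse}

Let $\alpha$ be a Besse contact form on $(\Sigma,\xi)$ with Reeb
vector field $R$ and Reeb flow $\phi_t$. By Wadsley's
theorem~\cite{Wadsley} the orbits have a common period. We scale
$\alpha$ so that the least common period is $1$. The flow is then an
effective action of $S^1=\R/\Z$ with finite isotropy groups, of which
only finitely many occur. The form is Zoll if and only if this action
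is free.

Fix an $S^1$-invariant metric on $\xi$, and let $J$ be the
$d\alpha$-compatible complex structure obtained from it by polar
decomposition. Then $d\phi_t$ is unitary on $\xi$. If $\alpha$ is
reversible, then $\iota\phi_t\iota=\phi_{-t}$, so $\iota$ and the flow
generate a compact group. In that case we choose the metric invariant
under this group, which makes $d\iota$ complex antilinear on $\xi$.

A {\em critical manifold} is a pair $(C,\eta)$, where $\eta>0$ and $C$
is a connected component of the fixed point set of $\phi_\eta$. The
numbers $\eta$ which occur form a discrete set of rational numbers.

\begin{lemma}\label{top}
Let $(C,\eta)$ be a critical manifold. Then $C$ is a closed contact
submanifold with $T_xC=\ker(d\phi_\eta(x)-\id)$. Its dimension is $1$,
$3$ or $5$, and it is $5$ if and only if $\eta\in\N$. The rational
Poincar\'e polynomial of $C/S^1$ is $1$, $1+t^2$ or $(1+t^2)^2$,
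respectively.
\end{lemma}

\textbf{Proof: }
The map $\phi_\eta$ has finite order, so $C$ is a submanifold with the
stated tangent space. This space is spanned by $R$ and a complex
subspace of $\xi$. Hence $C$ is a contact submanifold of odd
dimension. Since the action is effective, $C=\Sigma$ holds exactly for
$\eta\in\N$.

If $\dim C=1$, then $C/S^1$ is a point. Suppose that $\dim C=3$. Some
power of $\phi_\eta$ has prime order $p$. The component of its fixed
point set which contains $C$ has odd dimension less than $5$, so it
equals $C$. The Smith inequality~\cite[Chapter III]{Bredon} gives
$$
  \dim H_*(C;\Z_p)\leq\dim H_*(\Sigma;\Z_p)=4.
$$
As $C$ is a closed oriented three-manifold, this implies
$b_1(C)\leq1$. The quotient $C/S^1$ is a closed oriented surface whose
first rational cohomology injects into that of $C$. So it is a sphere.

Finally, $B=\Sigma/S^1$ is a closed oriented orbifold of dimension
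four. The rational Gysin sequence gives $b_1(B)=0$ and
$b_2(B)=b_2(\Sigma)+1=2$. Poincar\'e duality gives $b_3(B)=0$ and
$b_4(B)=1$.
\hfill$\square$

The {\em index} of a critical manifold is
$$
  \mu(C,\eta):=\mu_{CZ}(C,\eta)-\frac{\dim C-1}{2}.
$$
Here $\mu_{CZ}$ is the Robbin-Salamon index~\cite{RS} of the
linearized flow on $\xi$ along an orbit of period $\eta$ in $C$, taken
in a trivialization which extends over a spanning disk.

\begin{lemma}\label{index}
There are an integer $\kappa$ and a trivialization of $\det_\C\xi$ in
which $d\phi_t$ acts as multiplication by $e^{2\pi i\kappa t}$. If
$d\phi_\eta|_\xi$ has the eigenvalues $e^{-2\pi i\vartheta_1}$,
$e^{-2\pi i\vartheta_2}$ along $C$, with $\vartheta_j\in[0,1)$, then
\begin{equation}\label{mu}
  \mu(C,\eta)=2(\kappa\eta+\vartheta_1+\vartheta_2)-2.
\end{equation}
This is an even integer, and
$$
  \mu(C,\eta+1)=\mu(C,\eta)+2\kappa,\qquad
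  \mu(\Sigma,j)=2\kappa j-2\quad(j\in\N).
$$
\end{lemma}

\textbf{Proof: }
The bundle $\xi\oplus\C\cong T(T^*S^3)|_\Sigma$ is trivial. So
$\det_\C\xi$ has a unitary trivialization, which is unique up to
homotopy because $\Sigma$ is simply connected. In this trivialization
$d\phi_t(x)$ acts by $\exp\bigl(2\pi i\int_0^th(\phi_sx)\,ds\bigr)$
for a smooth function $h$. The number $\kappa=\int_0^1h(\phi_sx)\,ds$
is an integer, hence independent of $x$. The function
$g(x)=\int_0^1s\,h(\phi_sx)\,ds$ satisfies $dg(R)=h-\kappa$.
Multiplying the trivializing section by $e^{2\pi ig}$ therefore
replaces $h$ by $\kappa$.

A path in $U(2)$ starting at the identity is determined, up to
homotopy with fixed ends, by its end point and the rotation number
$\rho$ of its determinant. If the end point has the eigenvalues
$e^{-2\pi i\vartheta_j}$, the path is thus homotopic to a conjugate of
$$
  s\mapsto{\rm diag}\bigl(e^{2\pi i\theta_1s},e^{2\pi i\theta_2s}\bigr),
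  \qquad \theta_1+\theta_2=\rho,\quad
  \lceil\theta_j\rceil=\theta_j+\vartheta_j .
$$
The $j$-th factor has Robbin-Salamon index $2\theta_j$ if
$\theta_j\in\Z$, and $2\lceil\theta_j\rceil-1$ otherwise. Subtracting
$1$ for each integer $\theta_j$ leaves the even integer
\begin{equation}\label{path}
  2\lceil\theta_1\rceil+2\lceil\theta_2\rceil-2
  =2(\rho+\vartheta_1+\vartheta_2)-2 .
\end{equation}
For an orbit in $(C,\eta)$ we have $\rho=\kappa\eta$, and exactly
$(\dim C-1)/2$ of the $\theta_j$ are integers. This proves~(\ref{mu}),
and the last two formulas follow from it.
\hfill$\square$

The next lemma contains all that we use about reversibility.

\begin{lemma}\label{reverse}
Assume that $\alpha$ is reversible.
\begin{description}
\item[(i)] If $(C,\eta)$ is a critical manifold, then $(\iota C,\eta)$
is a critical manifold of the same index.
\item[(ii)] No Reeb orbit is mapped to itself by $\iota$.
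\item[(iii)] Let $(C,\eta)$ be a critical manifold with $\dim C=3$ and
$\iota C=C$, all of whose points have isotropy group $\Z_k$. Then
$k\int_{C/S^1}d\alpha$ is a positive even integer.
\end{description}
\end{lemma}

\textbf{Proof: }
The maps $\phi_\eta$ and $\phi_{-\eta}=\iota\phi_\eta\iota$ have the
same fixed points. For $x\in C$, the antilinear map $d\iota$
conjugates $d\phi_\eta(\iota x)|_\xi$ to the inverse of
$d\phi_\eta(x)|_\xi$. So these two unitary maps have the same
eigenvalues, and (i) follows from~(\ref{mu}).

Since $\iota_*R=-R$, the involution would reverse the orientation of
an invariant orbit and hence have a fixed point on it. This proves
(ii).

In (iii), the projection $C\to S=C/S^1$ is a principal circle bundle
with connection form $k\alpha$. So $e=k\int_Sd\alpha$ is an integer,
equal up to sign to the Euler number. It is positive for the
orientation of $S$ given by $d\alpha$. By (ii), $\iota$ induces a free
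involution of $S$. This is covered by an antilinear involution of the
associated complex line bundle. As a real bundle, the latter is
therefore pulled back from $S/\iota$. A double covering of closed
connected surfaces induces zero on $H^2(\,\cdot\,;\Z_2)$. Hence the
second Stiefel-Whitney class vanishes and $e$ is even.
\hfill$\square$

\section{Floer homology in positive action}\label{sec:floer}

In this section we collect the known facts on Floer homology that we
need and prove Proposition~\ref{compute}.

Realize $(\Sigma,\alpha)$ as a star-shaped hypersurface in
$(T^*S^3,\lambda)$, where $\lambda$ is the Liouville form. Write it as
the zero set of a Hamiltonian $H$ whose vector field on $\Sigma$ is
$R$. The functional studied in~\cite{CF} is
$$
  \mathcal{A}^H(v,\eta)=\int_0^1v^*\lambda-\eta\int_0^1H(v(t))\,dt .
$$
Its critical points are the Reeb orbits, with period and action both
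equal to $\eta$. For a Besse form it is Morse-Bott by Lemma~\ref{top},
and the components of its critical set in positive action are the
critical manifolds of Section~\ref{sec:besse}.

We denote by $HF^+_*$ the Floer homology in the range of positive
actions. By~\cite{CFO} it is the positive symplectic homology of the
domain bounded by $\Sigma$. We use this description to define it over
$\Q$ and to define $HF_*^{+,S^1}$, see~\cite{Viterbo,BO}. Our grading
is that of~\cite{CF} increased by $\frac12$. Thus a nondegenerate
orbit gives generators in degrees $\mu_{CZ}$ and $\mu_{CZ}+1$. The cap
product with $a$ counts Floer trajectories $u$ for which $u(0,0)$ lies
in a generic cotangent fibre~\cite{Floer}. It lowers the degree by
three and does not increase the action.

The following properties are standard. For (F1) and (F2)
see~\cite{Viterbo,BO,Gutt}, and for (F3) see~\cite{Pozniak}
and~\cite[Appendix B]{KvK}.

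\begin{description}
\item[(F1)] Up to isomorphism, the graded vector spaces $HF_*^+$ and
$HF_*^{+,S^1}$ and the cap product do not depend on the star-shaped
hypersurface.

\item[(F2)] Let $\eta_1<\eta_2<\dots$ be the positive periods of a
Besse form and put $\eta_0=0$. The action filtration gives long exact
sequences
$$
  \dots\to HF_k^{\leq\eta_{i-1}}\to HF_k^{\leq\eta_i}\to
  HF_k^{\eta_i}\to HF_{k-1}^{\leq\eta_{i-1}}\to\dots
$$
with $HF_*^{\leq0}=0$ and $HF_*^+=\varinjlim HF_*^{\leq\eta_i}$. All
maps commute with the cap product up to sign. There are corresponding
exact sequences for the equivariant groups.

\item[(F3)] The groups of a single action level are
$$
  HF_k^\eta=\bigoplus_CH_{k-\mu(C,\eta)}(C;o_C),\qquad
  HF_k^{\eta,S^1}=\bigoplus_CH^{S^1}_{k-\mu(C,\eta)}(C;o_C).
$$
The sums run over the critical manifolds of period $\eta$, and $o_C$
is the rational local system of orientations. On $HF_*^\eta$ the class
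$a$ acts, up to sign, by the ordinary cap product with $a|_C$.
\end{description}

The last statement reflects the fact that a flow line between two
generators of equal action has no cascades, and so is a Morse flow
line in $C$.

\begin{lemma}\label{orient}
For a Besse form the local systems $o_C$ are equivariantly trivial.
\end{lemma}

\textbf{Proof: }
The fibre of $o_C$ at an orbit is the orientation line of the
determinant of a Cauchy-Riemann operator on a capping plane. The
asymptotic operator is that of the orbit, shifted by a small constant.
On the trivial summand spanned by the Liouville and Reeb vector
fields, this operator is rotation invariant and is the same for all
orbits in $C$. So this summand contributes a trivial local system.

On $\xi$ the asymptotic operator is complex linear, because the
linearized flow commutes with $J$. Hence we can take the capping
operator on $\xi$ to be complex linear. Such operators form a convex
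set, and their determinant lines carry the complex orientation. This
orientation depends continuously on the orbit and is preserved by
rotations. It gives the required trivialization.
\hfill$\square$

\begin{lemma}\label{perfect}
For every Besse form,
$$
  \sum_k\dim HF_k^{+,S^1}\,t^k=
  \sum_{(C,\eta)}t^{\mu(C,\eta)}(1+t^2)^{(\dim C-1)/2},
$$
where the sum runs over all critical manifolds.
\end{lemma}

\textbf{Proof: }
The circle acts on each $C$ with finite isotropy groups. So
Lemma~\ref{orient} gives $H_*^{S^1}(C;o_C)=H_*(C/S^1;\Q)$. By
Lemmas~\ref{top} and~\ref{index}, the groups $HF_*^{\eta,S^1}$ are
concentrated in even degrees. Hence all connecting homomorphisms in
the equivariant sequences of (F2) vanish, and the dimensions add up.
\hfill$\square$

\textbf{Proof of Proposition~\ref{compute}: }
By (F1) we may use the round metric with geodesics of length $1$. Its
critical manifolds are $(\Sigma,j)$, $j\in\N$. They have
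$\mu_{CZ}=4j$, see~\cite[Section 4]{CF}, and hence index $4j-2$. By
Lemma~\ref{perfect} the equivariant Poincar\'e series is
$$
  \sum_{j\geq1}t^{4j-2}(1+t^2)^2=\frac{t^2(1+t^2)}{1-t^2}.
$$
For the second statement, (F3) gives $HF_k^{\leq1}=H_{k-2}(\Sigma;\Q)$.
Let $y\in HF_5^{\leq1}$ be the class of a section of $\Sigma\to S^3$.
Then $a\cap y$ is, up to sign, the class of a point. The higher action
levels contribute only in degrees at least $6$, so the map
$HF_2^{\leq1}\to HF_2^+$ is injective. Thus the image of $y$ in
$HF_5^+$ has nonzero cap product with $a$.
\hfill$\square$

{\em Remark. }
For a Riemannian metric one may replace $HF_*^+$ by the homology of
the free loop space relative to the constant loops, filtered by
length. Then (F1)--(F3) are statements of classical Morse-Bott theory,
and Lemma~\ref{orient} corresponds to the orientability of the
negative bundles proved in~\cite{RW}. For a general contact form no
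such description is available.

\section{Counting critical manifolds}\label{sec:count}

From now on $\alpha$ is a reversible Besse form with least common
period $1$. A point of $\Sigma$ is called {\em exceptional} if its
isotropy group is nontrivial.

\begin{prop}\label{strata}
The exceptional points form a disjoint union of closed connected
three-dimensional submanifolds $C_1,\dots,C_r$, $r\geq0$, with the
following properties.
\begin{description}
\item[(i)] All points of $C_j$ have the same isotropy group
$\Z_{k_j}$, and $\iota C_j=C_j$.
\item[(ii)] The critical manifolds are the pairs $(\Sigma,\eta)$ with
$\eta\in\N$ and the pairs $(C_j,\eta)$ with
$\eta\in\frac{1}{k_j}\N\setminus\N$.
\item[(iii)] Exactly one critical manifold has index $2$, and all
others have index at least $4$.
\item[(iv)] $\kappa=2+\sum_{j=1}^r(k_j-1)$.
\end{description}
\end{prop}

\textbf{Proof: }
For $d=1,3,5$ let
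$$
  P_d(z):=\sum_{\dim C=d}z^{\mu(C,\eta)/2},
$$
where the sum runs over the critical manifolds of dimension $d$.
Proposition~\ref{compute} and Lemma~\ref{perfect} give
\begin{equation}\label{count}
  P_1+(1+z)P_3+(1+z)^2P_5=\frac{z(1+z)}{1-z}=z+2z^2+2z^3+\cdots.
\end{equation}
In particular, the $P_d$ are power series without constant term and
with nonnegative integer coefficients, and (iii) holds. The rest of
the proof has three steps.

\textbf{Step 1: }\emph{There are no critical manifolds of dimension
one, and those of dimension three are invariant under $\iota$.}

By Lemma~\ref{reverse}(i) and (ii), the one-dimensional critical
manifolds of a given index come in pairs. So all coefficients of $P_1$
are even. Dividing~(\ref{count}) by $1+z$ gives
$$
  P_3+(1+z)P_5=\frac{z}{1-z}-\frac{P_1}{1+z}.
$$
Suppose that $P_1\neq0$ and let $cz^m$ be its lowest term. Then
$c\geq2$, and the coefficient of $z^m$ on the right is $1-c<0$. The
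left side has no negative coefficients. Hence $P_1=0$ and
\begin{equation}\label{count2}
  P_3+(1+z)P_5=z+z^2+z^3+\cdots.
\end{equation}
It follows that there is at most one three-dimensional critical
manifold of each index. By Lemma~\ref{reverse}(i) it is invariant
under $\iota$. This proves Step 1.

\textbf{Step 2: }\emph{The exceptional set has the stated form, and
(i) and (ii) hold.}

Let $x$ be an exceptional point with isotropy group $\Z_k$. Denote by
$C_x$ the component through $x$ of the fixed point set of
$\phi_{1/k}$. By Step 1 it has dimension three.

Let $(C,\eta)$ be any critical manifold with $x\in C$ and
$\eta\notin\N$. Then $\phi_\eta$ is a power of $\phi_{1/k}$, so
$C_x\subset C$. Both are closed connected three-manifolds, so $C_x=C$.
Thus two such manifolds $C$ which meet are equal, and the isotropy
group of any point of $C$ fixes all of $C$. The latter means that the
isotropy group is constant along $C$. Only finitely many manifolds $C$
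occur, since there are finitely many isotropy groups and their fixed
point sets are compact. Together with Step 1 this proves Step 2.

\textbf{Step 3: }\emph{We prove (iv).}

By Lemma~\ref{index} and (iii) we have $\kappa\geq2$, and
$$
  P_5=\frac{z^{\kappa-1}}{1-z^\kappa},\qquad
  P_3=\frac{Q(z)}{1-z^\kappa}.
$$
Here the polynomial $Q$ counts the critical manifolds with $0<\eta<1$.
By (ii) we have $Q(1)=\sum_j(k_j-1)$. Multiplying~(\ref{count2}) by
$1-z^\kappa$ gives
$$
  Q(z)+(1+z)z^{\kappa-1}=z+z^2+\dots+z^\kappa .
$$
Setting $z=1$ proves (iv), and hence the proposition.
\hfill$\square$

\section{The space of orbits}\label{sec:orbits}

In this section we prove Proposition~\ref{candidate} and
Theorem~\ref{main}. Let $\pi:\Sigma\to B=\Sigma/S^1$ be the
projection. By Lemma~\ref{top} and Proposition~\ref{strata}, the sets
$S_j=\pi(C_j)$ are disjoint two-spheres.

We identify $H^*(B;\R)$ with the equivariant cohomology of $\Sigma$.
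Let $u\in H^2(B;\R)$ be the class of the basic form $d\alpha$. Orient
$B$ and $S_j$ by $d\alpha$, and write $S_j$ also for the Poincar\'e
dual class. Then $\pi^*u=0$ in $H^2(\Sigma;\R)$, and
Lemma~\ref{reverse}(iii) gives
\begin{equation}\label{area}
  u^2=\int_\Sigma\alpha\wedge d\alpha\wedge d\alpha>0,\qquad
  u\cdot S_j=\frac{e_j}{k_j}\quad\text{with }e_j\in\{2,4,6,\dots\}.
\end{equation}
The next lemma is the usual ramification formula for Seifert bundles,
compare~\cite{Kollar}.

\begin{lemma}\label{chern}
The space $B$ is a closed almost complex four-manifold in which the
$S_j$ are almost complex submanifolds. Its first Chern class is
\begin{equation}\label{c1}
  c_1(B)=\kappa u+\sum_{j=1}^r\Bigl(1-\frac1{k_j}\Bigr)S_j .
\end{equation}
Moreover, $B$ has signature zero and $c_1(B)^2=8$.
\end{lemma}

\textbf{Proof: }
Away from the $C_j$ the action is free, and $J$ descends to the
quotient. The normal bundle $\nu_j$ of $C_j$ is an equivariant complex
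line bundle. Since the action on $\Sigma$ is effective, $\Z_{k_j}$
acts faithfully on its fibres. So $\nu_j^{\otimes k_j}$ descends to a
line bundle $N_j\to S_j$, and the map $w\mapsto w^{\otimes k_j}$
identifies $\nu_j/S^1$ with the total space of $N_j$. Using invariant
tubular neighbourhoods, this makes $B$ a smooth manifold and $\pi$ a
smooth map.

Choose an invariant unitary connection on $\nu_j$ for which the orbits
are horizontal. It induces a connection on $N_j$. The splittings into
horizontal and vertical parts define complex structures on
$T\nu_j/\R R$ and on $TN_j$ for which $d\pi$ is complex linear. The
first of these agrees with $J$ along $C_j$. After a homotopy of $J$
through invariant complex structures on $\xi\cong T\Sigma/\R R$, we
may assume that they agree near $C_j$. Then $J$ descends to an almost
complex structure on $B$ which preserves each $TS_j$.

The equivariant complex linear map $d\pi:\xi\to\pi^*TB$ has a
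determinant which vanishes to order $k_j-1$ along $C_j$ and nowhere
else. In equivariant cohomology we have $S_j=k_j[C_j]$, where $[C_j]$
is the class dual to $C_j$. Hence
$$
  c_1(B)=c_1^{S^1}(\xi)+\sum_j(k_j-1)[C_j]
  =c_1^{S^1}(\xi)+\sum_j\Bigl(1-\frac1{k_j}\Bigr)S_j .
$$
In the trivialization of Lemma~\ref{index}, the connection
$d-2\pi i\kappa\alpha$ on $\det_\C\xi$ is invariant and makes the
orbits horizontal. Its Chern form is $\kappa\,d\alpha$. So
$c_1^{S^1}(\xi)=\kappa u$, which proves~(\ref{c1}).

The Euler characteristic $\chi$ and the signature $\sigma$ of a closed
almost complex four-manifold satisfy $c_1^2=2\chi+3\sigma$ and
$\chi+\sigma\equiv0\pmod4$. By Lemma~\ref{top} we have $\chi=4$ and
$|\sigma|\leq b_2=2$. Hence $\sigma=0$ and $c_1^2=8$.
\hfill$\square$

\textbf{Proof of Proposition~\ref{candidate}: }
Since $\alpha$ is not Zoll, we have $r\geq1$. The adjunction formula
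for the sphere $S_j$ reads $c_1(B)\cdot S_j=2+S_j^2$. Insert
(\ref{area}) and~(\ref{c1}), and use that the spheres are disjoint.
This gives
\begin{equation}\label{adj}
  S_j^2=\kappa e_j-2k_j .
\end{equation}
By Proposition~\ref{strata}(iv) we have $\kappa\geq k_j+1$. Together
with $e_j\geq2$ this implies $S_j^2\geq2$. So the classes $S_j$ are
pairwise orthogonal and have positive squares. The intersection form
of $B$ has rank two and signature zero. Therefore $r=1$.

Drop the subscript $j$ and put $v=ku$. Then
$$
  \kappa=k+1,\qquad v\cdot S=e,\qquad S^2=(k+1)e-2k,
$$
and~(\ref{c1}) becomes $k\,c_1(B)=(k+1)v+(k-1)S$. Squaring this
identity gives
\begin{equation}\label{noether}
  8k^2=(k+1)^2v^2+2(k^2-1)e+(k-1)^2S^2 .
\end{equation}
Suppose that $e\geq4$. Since $k\geq2$, we get $S^2\geq2k+4\geq8$. As
$v^2>0$, the right side of~(\ref{noether}) is then strictly larger
than $8(k^2-1)+8=8k^2$, which is impossible.

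So $e=2$ and $S^2=2$. In particular, $C$ is a circle bundle over a
two-sphere with Euler number $\pm2$, hence diffeomorphic to $\R P^3$.
Equation~(\ref{noether}) now gives
$$
  (k+1)^2v^2=8k^2-4(k^2-1)-2(k-1)^2=2(k+1)^2 .
$$
Thus $v^2=v\cdot S=S^2=2$. The class $S-v$ is therefore orthogonal to
$v$ and has square zero. The orthogonal complement of $v$ is negative
definite, so $S=v$. Pulling back to $\Sigma$, we find
$$
  k[C]=\pi^*S=k\,\pi^*u=0\quad\text{in }H^2(\Sigma;\R).
$$
Since $H_3(\Sigma;\Z)\cong\Z$ has no torsion, $C$ is homologous to
zero.
\hfill$\square$

\textbf{Proof of Theorem~\ref{main}: }
Suppose that $\alpha$ is not Zoll. By Propositions~\ref{strata}
and~\ref{candidate}, every action level consists of a single critical
manifold, which is a copy of $\Sigma$ or of $C\cong\R P^3$. We
determine the levels which contribute to $HF_*^+$ in degrees $2$ and
$5$, using (F3) and Lemma~\ref{orient}.

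The rational homology of $\Sigma$ lies in degrees $0,2,3,5$. The
indices $\mu(\Sigma,j)$ are even and at least $2\kappa-2=2k\geq4$. So
these levels contribute nothing in degrees $2$ and $5$. A critical
manifold $(C,\eta)$ contributes in degrees $\mu(C,\eta)$ and
$\mu(C,\eta)+3$. By Proposition~\ref{strata}(iii) there is exactly one
period $\eta_*$ with $\mu(C,\eta_*)=2$, and all other indices are even
and at least $4$. Hence
$$
  HF_2^\eta=HF_5^\eta=0\qquad\text{for all }\eta\neq\eta_* .
$$
By (F2), the map $HF_5^{\leq\eta_*}\to HF_5^+$ is therefore
surjective, and the map $HF_2^{\leq\eta_*}\to HF_2^{\eta_*}$ is
injective.

On the level $\eta_*$ the cap product is the map
$H_3(C;\Q)\to H_0(C;\Q)$ given by evaluating $a$. It vanishes because
$C$ is homologous to zero. By the injectivity above, the cap product
vanishes on $HF_5^{\leq\eta_*}$. By the surjectivity, it vanishes on
$HF_5^+$. This contradicts Proposition~\ref{compute}, so $\alpha$ is
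Zoll.

The remaining statement follows as for Zoll metrics, compare
Ono~\cite{Ono}. Now $B$ is a simply connected manifold, and $d\alpha$
descends to an integral symplectic form $\omega$ on it. By
Proposition~\ref{strata}(iv) and Lemma~\ref{chern} we have
$c_1(B)=2[\omega]$. A closed symplectic four-manifold whose first
Chern class is a positive multiple of the symplectic class is
diffeomorphic to a del Pezzo surface~\cite{OO}. As $c_1(B)$ is
divisible by two, this surface is $S^2\times S^2$. By the
classification of symplectic forms on rational ruled
surfaces~\cite{LM}, $(B,\omega)$ is symplectomorphic to the product of
two spheres of area $1$.

The same holds for the round metric with geodesics of length $1$. Over
a simply connected base, a circle bundle with connection is determined
up to isomorphism by its curvature. Hence $\alpha$ is strictly
contactomorphic to the contact form of this metric.
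\hfill$\square$

\appendix

\section{Fundamental groups of even order}\label{app}

Here we prove Corollary~\ref{even}. As in~\cite{LS}, the aim is to
reduce it to the Blaschke conjecture for spheres. This is a theorem of
Berger, Kazdan, Weinstein and Yang: a metric on $S^n$ whose
injectivity radius equals its diameter has constant curvature.
See~\cite[Appendices D and E]{Besse} and~\cite{Yang}.

\textbf{Proof of Corollary~\ref{even}: }
The universal cover is $S^3$, and the lifted metric is Besse. By
Corollary~\ref{berger} we may assume that all its prime geodesics have
length $1$. By Proposition~\ref{strata}(iv) we then have $\kappa=2$.

Let $\tau$ be a deck transformation of order two, and denote its lift
to $\Sigma$ by the same letter. It has no fixed points on $S^3$, so it
preserves the orientation. It commutes with the flow, and we choose
$J$ invariant under $\tau$ as well.

Let $c$ be a shortest noncontractible closed geodesic in $S^3/\tau$,
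and let $L$ be its length. An initial covector $x\in\Sigma$ of a lift
of $c$ satisfies $\phi_L(x)=\tau(x)\neq x$. Hence $2L\in\N$ and
$L\notin\N$. It follows that $\phi_{1/2}(x)=\tau(x)$, and minimality
gives $L=\frac12$. Thus $x$ is a fixed point of the involution
$\psi=\tau\circ\phi_{1/2}$, and $d\psi(x)|_\xi$ is the linearized
return map of $c$. Write its eigenvalues as $e^{-2\pi i\vartheta_j}$
with $\vartheta_j\in[0,1)$.

Trivialize the contact structure along $c$ by a frame of the vertical
Lagrangian subbundle. This is possible because $S^3/\tau$ is
orientable. The determinant of the linearized flow along the double of
$c$ has rotation number $\kappa=2$. So along $c$ it has rotation
number $\rho=1$. In this trivialization the Morse index of $c$ equals
$\mu_{CZ}$ minus half the dimension of the fixed space of the return
map, see~\cite{Weber} and~\cite[Section 4]{CF}. The Morse index is
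zero because $c$ is shortest in its homotopy class.
Formula~(\ref{path}) therefore gives
$$
  0=2(1+\vartheta_1+\vartheta_2)-2 .
$$
Hence $\vartheta_1=\vartheta_2=0$ and $d\psi(x)=\id$. An involution of
a connected manifold whose derivative at a fixed point is the identity
is itself the identity. So $\phi_{1/2}=\tau$ on all of $\Sigma$.

Consequently, every unit speed geodesic starting at a point $q\in S^3$
reaches $\tau(q)$ at time $\frac12$. The distance from $q$ to
$\tau(q)$ is at least $L=\frac12$. So all these geodesics minimize up
to time $\frac12$. They do not minimize any longer, since they meet at
that time. The injectivity radius and the diameter are thus both equal
to $\frac12$, and the metric has constant curvature.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{Besse} A.~Besse, {\em Manifolds all of whose geodesics are
closed}, Springer (1978).

\bibitem{BO} F.~Bourgeois, A.~Oancea, {\em $S^1$-equivariant
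symplectic homology and linearized contact homology}, Int. Math. Res.
Not. (2017), 3849--3937.

\bibitem{Bredon} G.~Bredon, {\em Introduction to compact
transformation groups}, Academic Press (1972).

\bibitem{CF} K.~Cieliebak, U.~Frauenfelder, {\em A Floer homology for
exact contact embeddings}, Pacific J. Math. 239 (2009), 251--316.

\bibitem{CFO} K.~Cieliebak, U.~Frauenfelder, A.~Oancea, {\em
Rabinowitz Floer homology and symplectic homology}, Ann. Sci. \'Ec.
Norm. Sup\'er. 43 (2010), 957--1015.

\bibitem{Floer} A.~Floer, {\em Symplectic fixed points and holomorphic
spheres}, Comm. Math. Phys. 120 (1989), 575--611.

\bibitem{FLSc} U.~Frauenfelder, C.~Labrousse, F.~Schlenk, {\em Slow
volume growth for Reeb flows on spherizations and contact
Bott-Samelson theorems}, J. Topol. Anal. 7 (2015), 407--451.

\bibitem{FLSu} U.~Frauenfelder, C.~Lange, S.~Suhr, {\em A Hamiltonian
version of a result of Gromoll and Grove}, Ann. Inst. Fourier 69
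(2019), 409--419.

\bibitem{GG} D.~Gromoll, K.~Grove, {\em On metrics on $S^2$ all of
whose geodesics are closed}, Invent. Math. 65 (1981), 175--177.

\bibitem{Gutt} J.~Gutt, {\em The positive equivariant symplectic
homology as an invariant for some contact manifolds}, J. Symplectic
Geom. 15 (2017), 1019--1069.

\bibitem{Kollar} J.~Koll\'ar, {\em Circle actions on simply connected
5-manifolds}, Topology 45 (2006), 643--671.

\bibitem{KvK} M.~Kwon, O.~van Koert, {\em Brieskorn manifolds in
contact topology}, Bull. Lond. Math. Soc. 48 (2016), 173--241.

\bibitem{LM} F.~Lalonde, D.~McDuff, {\em $J$-curves and the
classification of rational and ruled symplectic 4-manifolds}, in:
Contact and symplectic geometry, Cambridge Univ. Press (1996), 3--42.

\bibitem{LS} S.~Lin, B.~Schmidt, {\em Real projective spaces with all
geodesics closed}, Geom. Funct. Anal. 27 (2017), 631--636.

\bibitem{OO} H.~Ohta, K.~Ono, {\em Notes on symplectic 4-manifolds
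with $b_2^+=1$, II}, Internat. J. Math. 7 (1996), 755--770.

\bibitem{Ono} K.~Ono, {\em Space of geodesics on Zoll three-spheres},
Adv. Stud. Pure Math. 34 (2002).

\bibitem{Pozniak} M.~Po\'zniak, {\em Floer homology, Novikov rings and
clean intersections}, Amer. Math. Soc. Transl. Ser. 2, 196 (1999),
119--181.

\bibitem{RW} M.~Radeschi, B.~Wilking, {\em On the Berger conjecture
for manifolds all of whose geodesics are closed}, Invent. Math. 210
(2017), 911--962.

\bibitem{RS} J.~Robbin, D.~Salamon, {\em The Maslov index for paths},
Topology 32 (1993), 827--844.

\bibitem{Uebele} P.~Uebele, {\em Symplectic homology of some Brieskorn
manifolds}, Math. Z. 283 (2016), 243--274.

\bibitem{Viterbo} C.~Viterbo, {\em Functors and computations in Floer
homology with applications I}, Geom. Funct. Anal. 9 (1999), 985--1033.

\bibitem{Wadsley} A.~Wadsley, {\em Geodesic foliations by circles}, J.
Differential Geom. 10 (1975), 541--549.

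\bibitem{Weber} J.~Weber, {\em Perturbed closed geodesics are periodic
orbits: index and transversality}, Math. Z. 241 (2002), 45--82.

\bibitem{Yang} C.~T.~Yang, {\em Odd-dimensional wiedersehen manifolds
are spheres}, J. Differential Geom. 15 (1980), 91--96.

\bibitem{Ziller} W.~Ziller, {\em Geometry of the Katok examples},
Ergodic Theory Dynam. Systems 3 (1983), 135--157.

\end{thebibliography}
\end{document}
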